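\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakt}{\mathfrak{t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
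\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\title{Primes dividing differences of special points on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Gross--Zagier bound on the primes dividing differences of singular moduli to all Shimura varieties, including those of exceptional type. Outside a finite set of primes that depends only on the variety, two distinct special points can be congruent only in characteristics that are at most the product of their discriminants. We also bound the depth of the congruence.

The proof uses no abelian varieties. In place of an endomorphism ring in characteristic~$p$, it uses Hecke operators that fix a point modulo~$p$, and it obtains their rationality and positivity properties by lifting fixed points to characteristic zero.
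\end{abstract}
\maketitle

\section{Introduction}

A \emph{singular modulus} is the $j$-invariant of an elliptic curve with complex multiplication (CM). Gross and Zagier~\cite{GZ} found that the difference of two singular moduli, although usually very large, has only small prime factors. If the discriminants $d_1$ and $d_2$ are fundamental and coprime, then every prime $p$ dividing the norm of the difference divides a positive integer of the form $(d_1d_2-n^2)/4$. Moreover, $p$ splits in neither of the two quadratic fields. Lauter and Viray~\cite{LVsing} treated arbitrary discriminants.

Bounds of this kind in higher dimension control the denominators of class polynomials, and so they are needed in explicit constructions of CM curves. For genus~$2$ they are due to Goren--Lauter, Bruinier--Yang and Lauter--Viray \cite{GL07, BY, LV}. For genus~$3$, see \cite{BCLLMNO, KLLNOS, IKLLMV}. K{\i}l{\i}\c{c}er, Lorenzo Garc\'ia and Streng~\cite{KLS} obtained a practical bound for Picard curves by studying the primes at which such a curve acquires an extra involution. There are also intersection formulas for CM points and special divisors on unitary and orthogonal Shimura varieties \cite{Howard, AGHM}, and results on pairs of CM abelian varieties with the same real multiplication~\cite{GL13}.

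The algebraic proofs of these results start from the endomorphism ring of an abelian variety in characteristic~$p$. This ring is a lattice with a positive definite form, and a congruence forces $p$ to divide a small integer built from that form. For Shimura varieties that are not of abelian type, such as those of type $E_6$ and~$E_7$, there is no abelian variety to reduce. No moduli interpretation of the exceptional ones is known.

Here we show that the Gross--Zagier phenomenon holds on every Shimura variety. We attach to a special point $x$ a positive definite lattice $L_x$ of discriminant $\Delta(x)$. A congruence between distinct special points $x$ and $y$ in large characteristic $p$ then produces a positive definite lattice $L_x+L_y$ whose discriminant is divisible by~$p$. This gives
\[ p\leq \Delta(x)\Delta(y), \]
together with a bound on the depth of the congruence and the analogue of the non-splitting condition (Theorem~\ref{thm:main}). The modular curve shows that the exponent in this inequality cannot be lowered in general. For the question of when a special point acquires an involution, which is the question of~\cite{KLS}, we get a bound that is linear in $\Delta(x)$ (Theorem~\ref{thm:involution}).

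The main external input is the existence of integral canonical models at large primes, due to Bakker, Shankar and Tsimerman~\cite{BST}. Several ideas are borrowed from the theory for abelian varieties. The Gram determinant comes from~\cite{GZ}. Letting the Hecke stabilizer of a point act on its formal neighbourhood is Chai's local stabilizer principle~\cite{Chai}, and in the Hodge type case this stabilizer comes from the group of self-isogenies studied by Kisin~\cite{Kisin17}. Our use of the Hodge filtration is modelled on Grothendieck--Messing theory and the period map of Gross and Hopkins~\cite{GH}. The step that replaces the endomorphism ring is in Section~\ref{sec:traces}.

We do not make the finite set of excluded primes explicit, and we obtain divisibilities rather than exact factorizations. Our results also say nothing about non-special loci, such as the hyperelliptic locus in genus~$3$, where large primes are observed~\cite{KLLRSS}.

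\section{Special points, discriminants, and the main theorem}\label{sec:statement}

This section fixes notation, defines the discriminant of a special point, and states the main result. For background on Shimura varieties, see \cite{Deligne, Milne}.

\subsection{Shimura varieties}

Let $(G,\mathcal{X})$ be a Shimura datum with $G$ adjoint and non-trivial. Write $\frakg$ for the Lie algebra of $G$, $d$ for its dimension and $r$ for its absolute rank. Let $K\subset G(\A_f)$ be a neat compact open subgroup. Let $S$ be the canonical model of
\[ S(\C)=G(\Q)\backslash \mathcal{X}\times G(\A_f)/K, \]
viewed over a number field $E\subset\Qbar\subset\C$ that contains the reflex field and over which all ideals of $\frakg_{\Qbar}$ are defined. Let $\calS$ be a model of $S$ of finite type over~$\OO_E$. Any two such models agree away from finitely many primes.

A prime $\frakp$ of $\Qbar$ above $p$ is given by an embedding $\Qbar\to\C_p$. Let $\OO$ be the ring of integers of $\C_p$ and $\frakm$ its maximal ideal. We normalize the valuation by $v(p)=1$, and for $m\in\Q$ we write $p^m$ for an element of valuation~$m$. Two points of $S(\Qbar)$ are \emph{congruent modulo~$\frakp$} if they extend to points of $\calS(\OO)$ with the same reduction. If they are distinct, then the \emph{depth} of the congruence is the largest $m\in\Q_{>0}$ such that they agree modulo~$p^m$.

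\begin{remark}
The restriction to adjoint groups is harmless. At sufficiently small level, any Shimura variety is finite \'etale over an adjoint one, and this remains true for the models at almost all primes. Such a map preserves the depth of a congruence.
\end{remark}

\subsection{Special points}

A point $x=[h,a]$ of $S$ is \emph{special} if the Mumford--Tate group of $h$ is a torus $T_x\subset G$. Special points are defined over~$\Qbar$. As $G$ is adjoint, the stabilizer of $h$ in $G(\R)$ is compact, hence so is~$T_x(\R)$.

Let $\mu_x$ be the Hodge cocharacter. It acts on $\frakg_\C$ with weights in $\{-1,0,1\}$, and we choose its sign so that $\Fil^i\frakg_\C$ is the sum of the spaces of weight at least~$i$. The torus $T_x$ is the smallest $\Q$-subgroup of $G$ through which $\mu_x$ factors. The field of definition $E(x)$ of $\mu_x$ is the \emph{reflex field} of~$x$. We write $\frakt_x=\Lie T_x$ and also view $\mu_x$ as an element of $\frakt_x\otimes\Qbar$.

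By a \emph{weight of $x$} we mean a character $\alpha$ of $T_x$ that occurs in $\frakg_{\Qbar}$, and we use the same letter for its derivative. The weights include the trivial character, and they generate the character group of~$T_x$.

\subsection{Discriminants}

Fix a lattice $\Lambda\subset\frakg$ that is closed under the Lie bracket and such that $\widehat\Lambda=\Lambda\otimes\widehat\Z$ is stable under~$K$. The form
\[ B(X,Y)=-\tr(\ad X\,\ad Y) \]
is integral on~$\Lambda$. For a special point $x=[h,a]$, let
\[ L_x=\{X\in\frakt_x : \Ad(a^{-1})X\in\widehat\Lambda\}. \]
The weights of $x$ take purely imaginary algebraic integer values on $L_x$, so $B$ makes $L_x$ into a positive definite integral lattice. Up to isometry it depends only on~$x$. The \emph{discriminant} of $x$ is its Gram determinant
\[ \Delta(x)=\disc L_x\in\Z_{>0}. \]

\subsection{The main result and an outline of its proof}

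\begin{theorem}\label{thm:main}
There is a positive integer $N$, depending only on $(G,\mathcal{X})$, $K$, $\Lambda$ and~$\calS$, with the following property. Let $x\neq y$ be special points of $S$ that are congruent with depth $m$ modulo a prime $\frakp$ above $p\nmid N$. Then
\[ p\leq\Delta(x)\Delta(y)\qquad\text{and}\qquad p^m\leq\bigl(\Delta(x)\Delta(y)\bigr)^{4r+3}. \]
If $p\nmid\Delta(x)\Delta(y)$, then $m$ is an integer and the following hold.
\begin{enumerate}
\item[(a)] There is a positive definite integral lattice $L$, which is the sum of isometric copies of $L_x$ and $L_y$, such that
\[ p^m\mid\disc L\qquad\text{and}\qquad \disc L\leq\Delta(x)\Delta(y). \]
\item[(b)] The prime $\frakp$ has residue degree greater than $1$ in both $E(x)$ and $E(y)$.
\end{enumerate}
\end{theorem}

In the inequalities, $p^m$ denotes the real number. In particular, for $p\nmid N$, no two special points of discriminant less than $\sqrt p$ have the same reduction.

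In Section~\ref{sec:reduction} we consider the group $\Gamma$ of prime-to-$p$ Hecke operators that fix the common reduction of $x$ and~$y$. It acts on the residue disc of that point. Section~\ref{sec:tori} shows that $\Gamma$ contains large subgroups of $T_x(\Q)$ and~$T_y(\Q)$.

A product of elements from the two tori is at first only an adelic element of~$G$. In Section~\ref{sec:traces} we show that many such products have a fixed point in characteristic zero. This makes them conjugate to elements of $G(\Q)$ that lie in a compact subgroup of~$G(\R)$. By interpolation, all products have rational and bounded traces, which gives a rational positive semidefinite form on $L_x\oplus L_y$.

Section~\ref{sec:hodge} compares the Hodge filtrations at $x$ and~$y$. It shows that $(\mu_x,-\mu_y)$ is close to the radical of this form without lying in it. The bounds follow in Section~\ref{sec:bounds}, and part~(b) is proved in Section~\ref{sec:degreeone}.

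We will enlarge $N$ several times, each time independently of $x$ and~$y$.

\section{Reduction of Shimura varieties}\label{sec:reduction}

In this section we describe how Hecke operators act on a residue disc and on the Hodge filtration over it. Let $p\nmid N$. We may assume that $p>d$, that $p$ is unramified in $E$, and that $K=K_pK^p$, where $K^p\subset G(\A_f^p)$ and $K_p$ is the full stabilizer of $\Lambda\otimes\Z_p$ in~$G(\Q_p)$. We fix an isomorphism $\C_p\cong\C$ that is the identity on~$\Qbar$, and we write $W\subset\OO$ for the ring of Witt vectors of~$\overline{\F}_p$.

\subsection{The Hecke action}

We use the following part of the theory of integral canonical models. In the abelian type case it is due to Kisin~\cite{Kisin10}.

\begin{theorem}[Bakker--Shankar--Tsimerman \cite{BST}]\label{thm:BST}
For all but finitely many $p$, the model $\calS\otimes\Z_{(p)}$ is smooth, the Shimura varieties of level $K_pK'$ with $K'\subset K^p$ open extend to finite \'etale covers of it, and the action of $G(\A_f^p)$ extends to the inverse limit $\calS^p$ of these covers.
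\end{theorem}

We put the exceptional primes into~$N$. As $G$ is adjoint and $K$ is neat, the map $\calS^p\to\calS\otimes\Z_{(p)}$ is a $K^p$-torsor, and
\[ \calS^p(\C)=G(\Q)\backslash \mathcal{X}\times G(\A_f)/K_p. \]
We let $G(\A_f^p)$ act on the left, by $\gamma[h,a]=[h,a\gamma^{-1}]$. For $g\in G(\A_f)$, we write $g_p$ and $g^p$ for its components at $p$ and away from~$p$.

\begin{lemma}\label{lem:charzero}
Suppose that $\gamma\in G(\A_f^p)$ fixes $[h,a]\in\calS^p(\C)$. Then $\gamma=(a^{-1}\delta a)^p$ for some $\delta\in G(\Q)$ with $\delta h=h$ and $(a^{-1}\delta a)_p\in K_p$. In particular, $\tr\Ad\gamma$ lies in $\Z_{(p)}$ and has absolute value at most~$d$.
\end{lemma}
\begin{proof}
The first statement is the meaning of the equality $[h,a\gamma^{-1}]=[h,a]$. The second follows because $\delta$ lies in a compact subgroup of $G(\R)$ and in a compact subgroup of~$G(\Q_p)$.
\end{proof}

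In this situation $\gamma[h',a]=[\delta h',a]$ for all $h'\in\mathcal{X}$. So $\gamma$ acts as $\delta$ on the tangent space at the fixed point, and on the fibre there of any automorphic vector bundle.

\subsection{Residue discs}

Fix a point $\bar x\in\calS^p(\overline{\F}_p)$, and let $\Gamma\subset G(\A_f^p)$ be its stabilizer. Let $R\cong W[[u_1,\dots,u_n]]$ be the completed local ring of $\calS_W$ at the image of~$\bar x$. It is the same at every level of the tower, so $\Gamma$ acts on it by $W$-algebra automorphisms.

The coordinates $u_i$ identify the set $\DD$ of points of $\calS^p(\OO)$ that reduce to $\bar x$ with~$\frakm^n$. The group $\Gamma$ acts on $\DD$ by power series over $W$, so it preserves depths of congruences. Let $\Gamma(k)$ be the subgroup of $\Gamma$ that acts trivially modulo the $k$th power of the maximal ideal of~$R$.

\begin{lemma}\label{lem:disc}
The following hold.
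\begin{enumerate}
\item We have $\Gamma\cap K^p=1$. An element of $\Gamma$ that is unipotent at every prime $\ell\neq p$ is trivial.
\item For every $k$, every element of $\Gamma$ has a positive power in~$\Gamma(k)$.
\item Suppose that $\varphi\in\Gamma$ fixes $x\in\DD$, and that its derivative $J$ at $x$ satisfies $\det(J-1)\neq0$. For every $m>0$ there is a $k$ such that each element of $\varphi\Gamma(k)$ has a fixed point $z\in\DD$ with $z\equiv x \bmod p^m$.
\item If moreover $\det(J-1)$ is a unit, then $x$ is the only fixed point of $\varphi$ in $\DD$, and its coordinates lie in~$W$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $K^p$ acts freely. An element that is unipotent at every $\ell$ has a positive power in~$K^p$. If it lies in $\Gamma$, then it has finite order and is therefore trivial. This proves~(1).

Modulo the $k$th power of the maximal ideal, an automorphism of $R$ has only finitely many coefficients. They lie in a finite subring of $W/p^k$, so the automorphism has finite order. This proves~(2).

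For (3), let $\gamma\in\Gamma(k)$ and $f(u)=\varphi\gamma(u)-u$. As $k\to\infty$, we have $f(x)\to0$ and $df(x)\to J-1$, uniformly in~$\gamma$. Let $c=v(\det(J-1))$. For large $k$ we get $v(\det df(x))=c$ and $v(f(x))>2c+m$. Hensel's lemma then gives a zero $z$ of $f$ with $v(z-x)>m$.

In the situation of (4), Hensel's lemma shows that $\varphi(u)-u$ has a zero in $(pW)^n$ and has only one zero in~$\frakm^n$.
\end{proof}

\subsection{The Hodge filtration}

Let $V\subset\frakg_{\Qbar}$ be the sum of the simple ideals on which the Hodge cocharacters act non-trivially. The representation $V$ gives a Hecke-equivariant vector bundle $\calV$ on the tower over $E$, with an integrable connection $\nabla$ and a filtration $\Fil^1\subset\Fil^0\subset\Fil^{-1}=\calV$; see \cite[Chapter~III]{Milne}. It has the following properties.
\begin{enumerate}
\item[(i)] There is a Hecke-equivariant identification $\Fil^1=\Omega^1$.
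\item[(ii)] The bundle $\calV$ is generated by the local sections of $\Fil^1$ and their first and second derivatives.
\item[(iii)] The map from the tangent bundle to $\Hom(\Fil^1,\calV/\Fil^1)$ induced by $\nabla$ is injective on every fibre.
\end{enumerate}
Indeed, write $V_\C=V^{-1}\oplus V^0\oplus V^1$ for the grading at a point of~$\mathcal{X}$. The tangent space is $V^{-1}$, which is dual to $V^1$, and $\nabla$ induces the Lie bracket on the graded pieces. On each simple ideal of $V$ the grading is non-trivial, so $[V^{-1},V^1]=V^0$ and $[V^{-1},V^0]=V^{-1}$, and no non-zero element of $V^{-1}$ commutes with~$V^1$.

After enlarging $N$, the bundle $\calV$, its connection and its filtration by subbundles extend to $\calS[1/N]$, and (i)--(iii) hold there. We pull this extension back to~$\calS^p$. Hecke operators are automorphisms of $\calS^p$, so they preserve integral differential forms and integral vector fields. By (i) and (ii), they therefore preserve the integral structure on~$\calV$.

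\begin{lemma}\label{lem:transport}
Let $x,y\in\DD$ be congruent with depth $m>1/(p-1)$. Let $D=\{z\in\DD: z\equiv x\bmod p^m\}$ and let $\Gamma_D\subset\Gamma$ be its stabilizer. There is a free $\OO$-module $M$ with an action $\rho$ of $\Gamma_D$, and there are isomorphisms $M\cong\calV_z$ for $z\in D$ that are compatible with this action. The filtrations induced on $M$ by $x$ and $y$ are congruent modulo $p^m$, but are not equal.
\end{lemma}
\begin{proof}
For a section $e$ of $\calV$ over $R$, the horizontal section with value $e(x)$ at $x$ is
\[ z\longmapsto\sum_{I}\frac{(x-z)^I}{I!}\,(\nabla^Ie)(z), \]
where $I$ runs over multi-indices. We have $v(I!)\leq(|I|-1)/(p-1)$ for $I\neq0$. So the series converges on $D$, and its terms with $|I|\geq2$ have valuation greater than~$m$. In particular, its value at $z$ is congruent to $e(z)$ modulo~$p^m$.

Let $M$ be the module of integral analytic horizontal sections on~$D$. The group $\Gamma_D$ acts on it, and evaluation at any $z\in D$ is an isomorphism. Taking $e\in\Fil^i$ gives the congruence of filtrations. Finally, by (iii), we can choose $e\in\Fil^1$ such that $\sum_i(x_i-y_i)(\nabla_ie)(y)$ has valuation exactly $m$ in $\calV_y/\Fil^1_y$. Hence the filtrations are distinct.
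\end{proof}

\section{Tori and Hecke operators}\label{sec:tori}

In this section we describe the Hecke operators that fix one special point. Let $x=[h,a]$ be a special point of $\calS^p$ that lies in~$\DD$. Put
\[ C_x=T_x(\Q_p)\cap a_pK_pa_p^{-1},\qquad U_x=T_x(\Q)\cap C_x,\qquad \iota_x(t)=(a^{-1}ta)^p. \]
For $t\in U_x$, the operator $\iota_x(t)$ fixes $x$, hence lies in~$\Gamma$. Its eigenvalues on the tangent space at $x$ are values $\alpha(t)$ of non-trivial weights.

We call a rational point $s$ of a torus $T$ \emph{generic} if no non-trivial character of $T_{\Qbar}$ sends it to a root of unity. If $T(\R)$ is compact, then every positive power of a generic point generates a dense subgroup of $T(\R)$, by Kronecker's theorem.

\begin{lemma}\label{lem:generic}
Let $T$ be a torus over $\Q$ and let $K_T\subset T(\A_f)$ be a compact open subgroup. Every element of $T(\A_f)$ has a positive power in $T(\Q)K_T$. Every open subgroup of $T(\Q_p)$ contains a generic point of~$T(\Q)$.
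\end{lemma}
\begin{proof}
The first statement is the finiteness of the class number of~$T$. For the second, choose a basis $\nu_i$ of the cocharacter group. Choose primes of $\Qbar$ above distinct rational primes $\ell_i\neq p$ at which $T$ is split. Apply the first statement to $\prod_i\nu_i(\ell_i)$, with $K_T$ small at~$p$. This gives $s\in T(\Q)$ in the given open subgroup and $j>0$ such that $\chi(s)$ has valuation $j\langle\chi,\nu_i\rangle$ at the $i$th prime, for every character~$\chi$. So $s$ is generic.
\end{proof}

We say that $X\in\frakt_x\otimes\C_p$ is \emph{Hecke-integral} if $\ad X$ is an $\OO$-linear combination of the operators $\Ad t$ with $t\in U_x$.

\begin{lemma}\label{lem:integral}
After enlarging $N$, the following hold for all $x$ as above.
\begin{enumerate}
\item The elements of $pL_x$ and the element $p\Delta(x)\mu_x$ are Hecke-integral.
\item Suppose $p\nmid\Delta(x)$. Then $T_x$ is unramified at $p$, and $\mu_x$ and the elements of $L_x$ are Hecke-integral. Moreover, $x$ has coordinates in $W$, and there is a $t\in U_x$ such that $x$ is the only fixed point of $\iota_x(t)$ in~$\DD$.
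\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be the $\Z_p$-span of $\Ad(U_x)$. It is a $\Z_p$-algebra that preserves the lattice $\Lambda_x=\Ad(a_p)(\Lambda\otimes\Z_p)$, so it is finitely generated and closed.

The Galois group of the splitting field $E'$ of $T_x$ permutes the weights faithfully, so its order divides $e=d!$, which is prime to~$p$. The torus $\mathrm{Res}_{E'/\Q}(T_x)_{E'}$ satisfies weak approximation. Applying the norm map, we see that the closure of $T_x(\Q)$ in $T_x(\Q_p)$ contains all $e$th powers. Hence
\begin{equation}\label{eq:powers}
\Ad(t^e)\in\mathcal{A}\qquad\text{for all } t\in C_x.
\end{equation}

Let $X\in L_x$. Then $\exp(pX/e)\in C_x$, so $Y=\exp(p\ad X)-1$ lies in~$\mathcal{A}$. As $Y/p$ preserves $\Lambda_x$, the Cayley--Hamilton theorem gives $Y^i\in p^{i-d+1}\Z_p[Y]$ for $i\geq d$. Since $p>d$, it follows that $Y^i/i\in\mathcal{A}$ for all $i\geq1$. Therefore $p\ad X=\log(1+Y)\in\mathcal{A}$. Next, $B(\mu_x,X)$ is a sum of terms $-\alpha(\mu_x)\alpha(X)$, so it lies in~$\OO$. This gives $\Delta(x)\mu_x\in L_x\otimes\OO$ and proves~(1).

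For (2), note that $T_x$ is generated over $\Qbar$ by the Galois conjugates of~$\mu_x$. These are cocharacters of a maximal torus of $G$ whose pairings with all roots lie in $\{-1,0,1\}$, and there are only finitely many such cocharacters. So, as $x$ varies, there are only finitely many possibilities for the character group of $T_x$ together with its set of weights. In particular, we may assume that distinct weights are distinct modulo~$p$.

Let $X_*$ be the cocharacter group of~$T_x$. The weights are integral on $L_x$ and generate the character group, so $L_x\otimes\OO\subset X_*\otimes\OO$. The form $B$ is integral on the larger module and unimodular on the smaller one, so the two are equal. Inertia at $p$ thus acts trivially on $X_*\otimes\overline{\F}_p$, hence on $X_*$, as $p>2$. So $T_x$ extends to a torus $\calT$ over~$\Z_p$.

Choose $X\in L_x\otimes\OO$ such that the values $\alpha(X)$ of the weights are distinct modulo~$\frakm$. The projectors onto the weight spaces are polynomials in $\ad X$ over $\OO$, so they preserve $\Lambda_x\otimes\OO$. It follows that $\calT(\Z_p)\subset C_x$.

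Let $f=\dim T_x$. For distinct weights $\alpha$ and $\alpha'$, the points of $\calT(\F_p)$ at which $\alpha^e=\alpha'^e$ lie in the common kernel of the Frobenius conjugates of $(\alpha/\alpha')^e$. This subgroup has dimension less than $f$ and a bounded number of components, so it has $O(p^{f-1})$ points. On the other hand, $\#\calT(\F_p)\geq(p-1)^f$. So, after enlarging $N$, there is an $e$th power in $\calT(\Z_p)$ at which the weights take distinct values modulo~$\frakm$. By approximation, some $t\in U_x$ has the same property.

The weight projectors then lie in $\OO[\Ad t]$, so all of $X_*\otimes\OO$ is Hecke-integral. Also $\alpha(t)\not\equiv1$ for every non-trivial weight $\alpha$, so Lemma~\ref{lem:disc}(4) applies to~$\iota_x(t)$.
\end{proof}

\section{Using fixed points to get rational traces}\label{sec:traces}

From now on, $x$ and $y$ are as in Theorem~\ref{thm:main}. We lift them to points $x=[h,a]$ and $y=[h',a']$ of $\calS^p(\OO)$ with the same reduction~$\bar x$. The lifts lie in $\DD$ and are congruent with depth~$m$. In this section we show that products of elements of $\iota_x(U_x)$ and $\iota_y(U_y)$ have the traces of a rational representation of a compact group.

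Choose generic points $s\in U_x$ and $s'\in U_y$. The derivative of $\iota_x(s)$ at $x$ does not have $1$ as an eigenvalue. By Lemma~\ref{lem:disc}, we can choose positive integers $k$ and $\kappa$ such that
\begin{equation}\label{eq:fixed}
\text{every element of $\iota_x(s)\Gamma(k)$ has a fixed point $z\equiv x\bmod p^m$,}
\end{equation}
and such that $\iota_x(s)^\kappa$ and $\iota_y(s')^\kappa$ lie in~$\Gamma(k)$.

For $l\geq1$ and $\mathbf t=(t_1,t_1',\dots,t_l,t_l')\in(T_x\times T_y)^l(\Q)$, put
\[ \gamma(\mathbf t)=\iota_x(t_1)\iota_y(t_1')\cdots\iota_x(t_l)\iota_y(t_l'). \]
We have $\Ad\iota_x(t)=\sum_\alpha\alpha(t)\pi_\alpha$ and $\Ad\iota_y(t')=\sum_\beta\beta(t')\pi'_\beta$. Here $\alpha$ and $\beta$ run over the weights of $x$ and $y$, and $\pi_\alpha$ and $\pi'_\beta$ are projectors on $\frakg_{\Qbar}\otimes\A_f^p$. For an ideal $\fraka$ of $\frakg_{\Qbar}$, we can therefore write
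\begin{equation}\label{eq:F}
F_l^{\fraka}(\mathbf t):=\tr(\Ad\gamma(\mathbf t)\mid\fraka)=\sum_\chi c^{\fraka}_\chi\,\chi(\mathbf t).
\end{equation}
This is a finite sum over characters $\chi$ of $(T_x\times T_y)^l$, with coefficients in $\Qbar\otimes\A_f^p$. For $l=1$ the coefficients are $c^{\fraka}_{\alpha\beta}=\tr(\pi_\alpha\pi'_\beta\mid\fraka)$. We omit the superscript when $\fraka=\frakg_{\Qbar}$.

\begin{proposition}\label{prop:traces}
The following hold.
\begin{enumerate}
\item The coefficients $c^{\fraka}_\chi$ lie in $\Qbar$, and $F_l$ is a regular function defined over~$\Q$.
\item We have $|F_l|\leq d$ on $(T_x\times T_y)^l(\R)$.
\item We have $F_1(t,t')\in\Z_{(p)}$ for all $t\in U_x$ and $t'\in U_y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Sigma_l$ be the set of tuples
\[ \mathbf t=(s^{1+\kappa i_1},\,s'^{\kappa j_1},\,s^{\kappa i_2},\,s'^{\kappa j_2},\,\dots,\,s^{\kappa i_l},\,s'^{\kappa j_l}) \]
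with all $i_\nu,j_\nu\in\Z$. It is dense in $(T_x\times T_y)^l(\R)$, hence Zariski dense. For $\mathbf t\in\Sigma_l$, the element $\gamma(\mathbf t)$ lies in $\iota_x(s)\Gamma(k)$, so it has a fixed point in $\calS^p(\C)$. By Lemma~\ref{lem:charzero}, it is conjugate to an element of~$G(\Q)$. We get
\[ F^{\fraka}_l(\mathbf t)\in\Qbar,\qquad F_l(\mathbf t)\in\Q,\qquad |F_l(\mathbf t)|\leq d. \]
The characters in \eqref{eq:F} are linearly independent on $\Sigma_l$, so each coefficient is a $\Qbar$-linear combination of these values. Now (1) and (2) follow by density.

For (3), let $\gamma=\iota_x(t)\iota_y(t')$. By (1), the traces of all positive powers of $\Ad\gamma$ are rational, so its characteristic polynomial $P$ is rational. Choose $b>0$ with $\gamma^b\in\Gamma(k)$. By \eqref{eq:fixed} and Lemma~\ref{lem:charzero}, we have
\[ \tr\Ad\bigl(\iota_x(s^{1+\kappa i})\gamma^{bj}\bigr)\in\Z_{(p)}\qquad\text{for all } i,j\geq0. \]
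By Zariski density, the identity is a $\Q$-linear combination of finitely many of the operators $\Ad(s^{1+\kappa i})$. So the numbers $\tr\Ad\gamma^{bj}$ are $p$-adically bounded as $j$ varies. They are the power sums of the $b$th powers of the roots of~$P$. Hence these roots are integral at $p$, and so is their sum.
\end{proof}

Let $H\subset T_x\times T_y$ be the common kernel of the characters $(t,t')\mapsto\alpha(t)\beta(t')$ for which $c_{\alpha\beta}\neq0$. It is defined over $\Q$ because $F_1$ is. The next lemma plays the role of the positivity of the Rosati involution.

\begin{lemma}\label{lem:positive}
The numbers $c_{\alpha\beta}$ are real and non-negative. For $(t,t')\in H(\Q)\cap(U_x\times U_y)$, we have $\iota_x(t)\iota_y(t')=1$.
\end{lemma}
\begin{proof}
Choose a prime $\ell\neq p$ and an embedding $\Q_\ell\to\C$. Then $\Ad\iota_x$ and $\Ad\iota_y$ give a $d$-dimensional complex representation of the free product of $T_x(\R)$ and~$T_y(\R)$. Its character is given by the functions $F_l$, so it is bounded. Let $\sigma$ be its semisimplification. The trace form is non-degenerate on the algebra spanned by the image of $\sigma$, so this image is bounded. Thus $\sigma$ is unitary for some inner product.

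The weight projectors of $T_x(\R)$ and $T_y(\R)$ in $\sigma$ are then orthogonal projectors. As $c_{\alpha\beta}$ is the trace of a product of two of them, it is non-negative.

For $(t,t')\in H(\Q)$, we have $F_1(t,t')=\sum c_{\alpha\beta}=d$, so the unitary matrix $\sigma(t)\sigma(t')$ is the identity. Therefore $F_l(t,t',\dots,t,t')=d$ for all~$l$. By Proposition~\ref{prop:traces}(1), this means that $\iota_x(t)\iota_y(t')$ is unipotent at every prime different from~$p$. If it lies in $\Gamma$, then it is trivial by Lemma~\ref{lem:disc}(1).
\end{proof}

For $\xi=(X,Y)\in\frakt_x\oplus\frakt_y$, put
\[ \lambda_{\alpha\beta}(\xi)=\alpha(X)+\beta(Y)\qquad\text{and}\qquad \iota(\xi)=\Ad(a^{-1})X+\Ad(a'^{-1})Y\in\frakg\otimes\A_f^p. \]
Since $\sum_\beta c_{\alpha\beta}=\tr\pi_\alpha$ and $\sum_\alpha c_{\alpha\beta}=\tr\pi'_\beta$, we have
\begin{equation}\label{eq:Q}
Q(\xi,\eta):=B(\iota(\xi),\iota(\eta))=-\sum_{\alpha,\beta}c_{\alpha\beta}\,\lambda_{\alpha\beta}(\xi)\lambda_{\alpha\beta}(\eta).
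\end{equation}
This value lies in both $\A_f^p$ and $\Qbar$, so it is rational. The form $Q$ restricts to $B$ on $\frakt_x$ and on~$\frakt_y$. The $\lambda_{\alpha\beta}$ are purely imaginary on real vectors, so Lemma~\ref{lem:positive} shows that $Q$ is positive semidefinite with radical $\Lie H$.

\section{Hodge filtrations and congruences}\label{sec:hodge}

So far we have only used that $x$ and $y$ lie in the same residue disc. We now bring in the depth of the congruence, through the vector
\[ w=(\mu_x,-\mu_y)\in(\frakt_x\oplus\frakt_y)\otimes\Qbar. \]
To treat all primes at once, let
\[ (\epsilon,\theta)=\begin{cases}(1,1)&\text{if } p\nmid\Delta(x)\Delta(y),\\ (p,\ p\Delta(x)\Delta(y))&\text{otherwise.}\end{cases} \]
By Lemma~\ref{lem:integral}, the elements of $\epsilon L_x$ and $\epsilon L_y$ are Hecke-integral, and so are $\theta\mu_x$ and~$\theta\mu_y$.

\begin{proposition}\label{prop:hodge}
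Suppose $m>1/(p-1)$. Then
\begin{enumerate}
\item $\theta\,Q(w,\xi)\in p^m\OO$ for all $\xi\in\epsilon(L_x\oplus L_y)$, and
\item there is a pair $(\alpha,\beta)$ with $c_{\alpha\beta}\neq0$ such that $\lambda_{\alpha\beta}(w)$ is a unit in~$\OO$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the notation of Lemma~\ref{lem:transport}. The groups $\iota_x(U_x)$ and $\iota_y(U_y)$ each fix a point of $D$, so they lie in~$\Gamma_D$. The isomorphism $M\otimes\C\cong\calV_x\otimes\C=V_\C$ gives an algebraic representation $\rho_x$ of $T_x$ on $M\otimes\C$. It preserves the filtration $\Fil_x$, and $\rho_x(t)=\rho(\iota_x(t))$ for $t\in U_x$. In particular, Hecke-integral elements of $\frakt_x\otimes\C_p$ preserve~$M$. We define $\rho_y$ in the same way.

For $(t,t')\in\Sigma_1$, the operator $\iota_x(t)\iota_y(t')$ has a fixed point $z\in D$ by~\eqref{eq:fixed}. Computing its trace on $\calV_z$ with Lemma~\ref{lem:charzero} gives
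\[ \tr\bigl(\rho_x(t)\rho_y(t')\bigr)=F_1^V(t,t'). \]
By Zariski density, this holds on all of $T_x\times T_y$. So $c^V_{\alpha\beta}$ is also the trace of the product of the corresponding weight projectors on $M\otimes\C$.

Write $A(X,Y)=d\rho_x(X)+d\rho_y(Y)$. The operator $\ad\iota(w)$ vanishes on the ideal complementary to $V$, so in \eqref{eq:Q} we may take the trace on $V$ only. This gives
\begin{equation}\label{eq:compare}
Q(w,\xi)=-\sum_{\alpha,\beta}c^V_{\alpha\beta}\,\lambda_{\alpha\beta}(w)\lambda_{\alpha\beta}(\xi)=-\tr\bigl(A(w)A(\xi)\bigr).
\end{equation}

The filtrations $\Fil_x$ and $\Fil_y$ induce the same filtration on $M/p^mM$, with free graded pieces. The operators $d\rho_x(\theta\mu_x)$ and $d\rho_y(\theta\mu_y)$ preserve it, and both act as $i\theta$ on the $i$th graded piece. So their difference $\theta A(w)$ is zero on the graded pieces. For $\xi\in\epsilon(L_x\oplus L_y)$, the operator $A(\xi)$ also preserves this filtration. Hence $\theta A(w)A(\xi)$ has trace zero modulo $p^m$, and (1) follows from~\eqref{eq:compare}.

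By Lemmas \ref{lem:generic} and~\ref{lem:positive}, we have $\rho_x(t)\rho_y(t')=1$ on a Zariski dense subset of the identity component of~$H$. So $A$ vanishes on $\Lie H$. If $w$ were in $\Lie H\otimes\Qbar$, then we would get $d\rho_x(\mu_x)=d\rho_y(\mu_y)$. This implies $\Fil_x=\Fil_y$, contrary to Lemma~\ref{lem:transport}. So $\lambda_{\alpha\beta}(w)\neq0$ for some pair with $c_{\alpha\beta}\neq0$. This number is $\alpha(\mu_x)-\beta(\mu_y)\in\{\pm1,\pm2\}$, which proves~(2).
\end{proof}

\section{Using positivity to get bounds}\label{sec:bounds}

It remains to turn Proposition~\ref{prop:hodge} into a statement about one positive integer.

\begin{lemma}\label{lem:lattice}
Let $(L,Q)$ be a non-degenerate integral lattice. Let $w\in L\otimes\C_p$, and suppose that there is a linear form $\lambda:L\to\OO$ such that $\lambda(w)$ is a unit. If $c\in\C_p$ satisfies $Q(w,L)\subset c\OO$, then $\disc L\in c\OO$.
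\end{lemma}
\begin{proof}
By Cramer's rule, there is a $\xi\in L\otimes\OO$ with $(\disc L)\lambda=Q(\,\cdot\,,\xi)$. Evaluate both sides at~$w$.
\end{proof}

Let $L$ be the quotient of $L_x\oplus L_y$ by the radical of~$Q$. It is positive definite, and it is the sum of isometric copies of $L_x$ and~$L_y$. The standard inequality for sublattices of a Euclidean lattice gives
\[ \disc(L_x+L_y)\,\disc(L_x\cap L_y)\leq\disc L_x\,\disc L_y. \]
The lattice $L_x\cap L_y$ is integral, so its discriminant is at least~$1$. We get
\begin{equation}\label{eq:discbound}
0<\disc L\leq\Delta(x)\Delta(y).
\end{equation}

\begin{lemma}\label{lem:Lintegral}
The form $Q$ takes integer values on $\epsilon L$.
\end{lemma}
\begin{proof}
It is integral away from $p$, because $\iota$ maps $L_x\oplus L_y$ into the prime-to-$p$ part of~$\widehat\Lambda$. At $p$, we need only consider the pairing of $X\in\epsilon L_x$ with $Y\in\epsilon L_y$. These elements are Hecke-integral, so $\sum c_{\alpha\beta}\alpha(X)\beta(Y)$ is an $\OO$-linear combination of values of $F_1$ on $U_x\times U_y$. Now use Proposition~\ref{prop:traces}(3).
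\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for part \textup{(b)}]
Suppose first that $m>1/(p-1)$. The linear form $\lambda_{\alpha\beta}$ of Proposition~\ref{prop:hodge}(2) vanishes on the radical of $Q$ and maps $L$ into~$\OO$. We apply Lemma~\ref{lem:lattice} to $\epsilon L$, with $c=p^m/\theta$, and find
\begin{equation}\label{eq:divides}
m\leq v\bigl(\theta\disc(\epsilon L)\bigr).
\end{equation}

If $p\nmid\Delta(x)\Delta(y)$, then $x$ and $y$ have coordinates in $W$ by Lemma~\ref{lem:integral}. So $m$ is a positive integer and \eqref{eq:divides} applies. Together with \eqref{eq:discbound}, this gives (a), and hence both inequalities of the theorem.

If $p\mid\Delta(x)\Delta(y)$, then $p\leq\Delta(x)\Delta(y)$, and the second inequality is clear for $m\leq1$. For $m>1$, we use \eqref{eq:divides}. As $L$ has rank at most $2r$, we get
\[ p^m\leq p^{4r+1}\bigl(\Delta(x)\Delta(y)\bigr)^2\leq\bigl(\Delta(x)\Delta(y)\bigr)^{4r+3}.\qedhere \]
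\end{proof}

\begin{remark}
Part (a) gives more than a bound. Given Gram matrices $G_x$ and $G_y$ of $L_x$ and $L_y$, there are finitely many integer matrices $P$ for which
\[ \begin{pmatrix}G_x&P\\ P^{\mathrm t}&G_y\end{pmatrix} \]
is positive semidefinite. Each of them determines a candidate for $L$. Every prime of congruence divides $N\Delta(x)\Delta(y)$ or the discriminant of one of these candidates.
\end{remark}

\section{Primes of degree one}\label{sec:degreeone}

We now prove Theorem~\ref{thm:main}(b). Assume $p\nmid\Delta(x)\Delta(y)$, and suppose that $\frakp$ has residue degree $1$ in~$E(x)$. As $T_x$ is unramified at $p$, the cocharacter $\mu_x$ is then defined over~$\Q_p$. By Lemma~\ref{lem:integral}, there are $\varphi\in\iota_x(U_x)$ and $\psi\in\iota_y(U_y)$ whose only fixed points in $\DD$ are $x$ and $y$, respectively. We will show that they commute.

Let $\sigma$ be a Frobenius element at $\frakp$ over the compositum of $E$ and~$E(x)$. By the reciprocity law of the canonical model, we have $\sigma x=[h,\mu_x(b)a]$ for some $b\in\Q_p^*$ with $v(b)\neq0$. Let $K_T\subset T_x(\A_f)$ be a small compact open subgroup. By Lemma~\ref{lem:generic}, there are $j>0$ and $t\in T_x(\Q)$ with $t\in\mu_x(b)^jK_T$. Put $g=\iota_x(t)$. For sufficiently small $K_T$, we have
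\[ \sigma^jx=gx\qquad\text{and}\qquad g\in K^p\cap\psi K^p\psi^{-1}. \]

The Galois action commutes with the Hecke action, so $\psi$ fixes $\sigma^j\bar x=g\bar x$. Therefore
\[ \psi^{-1}g^{-1}\psi g\in\Gamma\cap K^p=1. \]
A character $\chi$ of $T_x$ with $\chi(t)=1$ satisfies $0=v(\chi(t))=j\,v(b)\langle\chi,\mu_x\rangle$. So $\mu_x$ factors through the Zariski closure of the group generated by $t$, and this closure must be~$T_x$. As $\psi$ commutes with $\iota_x(t)$, it commutes with~$\varphi$.

It follows that $\psi x$ is a fixed point of $\varphi$ in $\DD$, so $\psi x=x$. Then $x=y$, which is a contradiction. By symmetry the same holds for $E(y)$, and the proof of Theorem~\ref{thm:main} is complete.\qed

\section{Fixed loci of involutions}\label{sec:involutions}

The denominators of class polynomials in \cite{GL07, KLLNOS, KLS} come from primes at which a CM point reduces into the fixed locus of an involution. In this situation the two discriminants in Theorem~\ref{thm:main} are equal, and one of the two factors can be removed.

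Let $\tau\in G(\A_f)$ normalize $K$, stabilize $\widehat\Lambda$ and satisfy $\tau^2\in K$. It acts on $S$ by $[h,a]\mapsto[h,a\tau]$, and this action extends to $\calS$ at every $p\nmid N$.

\begin{theorem}\label{thm:involution}
Let $x$ be a special point with $x\tau\neq x$. Suppose that $x$ and $x\tau$ are congruent with depth $m$ modulo a prime above $p\nmid N$. Then $p\leq2^r\Delta(x)$. If $p\nmid\Delta(x)$, then $p^m\leq2^r\Delta(x)$.
\end{theorem}
\begin{proof}
We may assume $p\nmid\Delta(x)$. Take $y=x\tau$, so that $T_y=T_x$, $L_y=L_x$ and $\mu_y=\mu_x$. As $\tau_p\in K_p$, the lift of $y$ to $\DD$ is $[h,a\tau']$ for some $\tau'\in\tau K\cap G(\A_f^p)$. Then $\tau'\in\Gamma$, so $\tau'^2\in\Gamma\cap K^p=1$.

It follows that the integral pairing $P(X,Y)=Q((X,0),(0,Y))$ on $L_x$ is symmetric. The restrictions of $Q$ to the antidiagonal and the diagonal in $L_x\oplus L_x$ are $2(B-P)$ and $2(B+P)$. So $q=B-P$ is an integral form with $0\leq q\leq2B$.

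Let $L_0\subset L_x$ be the radical of~$q$. The vector $w$ lies on the antidiagonal. By Proposition~\ref{prop:hodge} and Lemma~\ref{lem:lattice}, the number $p^m$ divides $\disc(L_x/L_0,q)$. On $L_x/L_0$, the form $q$ is at most twice the quotient metric of~$B$. So this discriminant is at most $2^r\Delta(x)/\disc(L_0,B)\leq2^r\Delta(x)$.
\end{proof}

The fixed scheme of $\tau$ is smooth at odd primes, so its components do not meet there. Hence Theorem~\ref{thm:involution} applies whenever a special point lies outside a component $Z$ of the fixed locus and reduces into the closure of~$Z$.

\section{Examples}\label{sec:examples}

We end by spelling out the theorems in four cases. In each of them we pass to a fixed neat normal level.

\vspace{2mm}

\textbf{Example 1.} Let $G=\mathrm{PGL}_2$ and $\Lambda=\mathrm{M}_2(\Z)/\Z$. If $x$ has CM by the quadratic order of discriminant $d_1$, then $L_x$ has rank one and $\Delta(x)=2|d_1|$. For two points with discriminants $d_1$ and $d_2$, and for $p\nmid Nd_1d_2$, Theorem~\ref{thm:main} says that $p^m$ divides a positive integer $d_1d_2-n^2$ and that $p$ is inert in both fields. This is the statement of Gross and Zagier.

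Conversely, suppose that $4p+1=3|d_2|$ for a fundamental discriminant $d_2$ prime to~$3$. A squarefree sieve gives infinitely many such primes~$p$. By \cite[Theorem~1.3]{GZ}, the prime $p$ divides the norm of the difference of singular moduli of discriminants $-3$ and~$d_2$. So the bound $p\leq\Delta(x)\Delta(y)$ is sharp up to a constant factor in this case.

\vspace{2mm}

\textbf{Example 2.} Picard curves $y^3=x^4+ax^2+bx+c$ are parametrized by a ball quotient for $\mathrm{PU}(2,1)$; see~\cite{Holzapfel}. The locus $b=0$ is a union of components of fixed loci of involutions. Suppose that the Jacobian has primitive CM by an order whose real cubic suborder is~$\OO_+$. Then $L_x$ contains a fixed multiple of $\sqrt{-3}\,(\OO_+/\Z)$, so $\Delta(x)\ll|\disc\OO_+|$. By Theorem~\ref{thm:involution}, the primes in the denominators of the invariants $a^3/b^2$, $ac/b^2$ and $c^3/b^4$ satisfy
\[ p\ll|\disc\OO_+|. \]
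The bound in \cite{KLS} has exponent $3/2$, but unlike ours it comes with an explicit constant.

\vspace{2mm}

\textbf{Example 3.} For $G=\mathrm{PGSp}_{2g}$, the locus of products of principally polarized abelian varieties is a union of components of fixed loci of the involutions $(1,-1)$. A curve of genus $g$ with CM Jacobian has singular stable reduction exactly when its Jacobian reduces into this locus. So its primes of stable bad reduction satisfy $p\ll_g\Delta(x)$.

\vspace{2mm}

\textbf{Example 4.} Let $G$ be the adjoint group of type $E_7$ attached to the exceptional Jordan algebra of Hermitian $3\times3$ matrices over the definite rational octonions. It acts on the tube domain of dimension~$27$. If $z$ is an imaginary quadratic point of the upper half plane, then the scalar matrix $z\cdot1$ is a special point with one-dimensional Mumford--Tate torus and reflex field~$\Q(z)$. The same is true of its translates under $G(\Q)$, which are dense.

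Let $x\neq y$ be two such points that are congruent with depth $m$ above $p\nmid N\Delta(x)\Delta(y)$. The lattice $L$ cannot have rank one, as its discriminant would then divide~$\Delta(x)$. So Theorem~\ref{thm:main} says that $p$ is inert in both reflex fields and that
\[ p^m\mid\Delta(x)\Delta(y)-n^2\qquad\text{for some } n\in\Z \text{ with } n^2<\Delta(x)\Delta(y). \]
The primes thus obey the same law as for singular moduli, on a variety that is not known to parametrize any family of motives.

\end{document}
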